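\documentclass{amsart}

\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cV}{{\mathcal V}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}{Theorem}

\begin{document}
\title{Infinitely many minimal hyperspheres in every dimension.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $n\geq4$ the round $n$-sphere contains infinitely many non-isometric embedded minimal $(n-1)$-spheres. They are obtained by resolving the crossing of two geodesics on an incomplete surface in a way that breaks the symmetry.
\end{abstract}

\maketitle

\section{Introduction.}
How far the topology of a minimal hypersurface determines its geometry depends on the dimension. A minimal two-sphere in the round three-sphere is an equator \cite{Alm,Cal}. Chern \cite{Che} asked whether the same is true of a {\em minimal hypersphere}, meaning an embedded minimal $S^{n-1}$ in the round $S^n$. This is the spherical Bernstein problem. The cone over a counterexample is a singularity of a minimal hypersurface that cannot be detected topologically.

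Counterexamples are now known for each $n\geq4$. The question studied here is how many there are. As far as we know, infinitely many have been found only in eight dimensions, the largest being $14$.

Most known examples come from symmetry. If a group of isometries has a two-dimensional quotient, then invariant minimal hypersurfaces are geodesics for a metric that degenerates along the boundary of the quotient \cite{HLa}. Norbury and Rubinstein \cite{NRu} treat this boundary as the incomplete point of a surface and look for closed geodesics avoiding it. Their difficulty is that a sequence of loops may converge to an arc through the incomplete point, with a change of topology upstairs. We begin with two such arcs and reverse a change of topology.

The following example shows what to expect. Write a point of $\bbR^{n+1}$ as
\[ (z,\tau,\zeta,w)\in\bbC\times\bbR\times\bbC\times\bbR^{n-4}. \]
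The unit sphere contains the equator $E=\{\tau=0\}$ and the minimal Clifford hypersurface $N=\{|z|^2=1/(n-1)\}\cong S^1\times S^{n-2}$. In the quotient by $SO(2)\times O(n-2)$ they are two geodesic arcs crossing once at right angles. Their union is smoothed by
\begin{equation}\label{eq:alg}
\Big(|z|^2-\frac{1}{n-1}\Big)\tau=\epsilon\,{\rm Re}(\bar z^m\zeta).
\end{equation}
For large $m$ this oscillates rapidly along $E\cap N$, as Scherk's surface does along the intersection of two planes. Such oscillation normally creates many handles. Here it creates none: for each fixed $z$, equation (\ref{eq:alg}) is a non-trivial linear equation in $(\tau,\zeta,w)$, so it defines a sphere. We show that minimal hypersurfaces of this shape exist.

\begin{thm}\label{th:main}
For every $n\geq4$ the round sphere $S^n$ contains infinitely many pairwise non-isometric embedded minimal hypersurfaces diffeomorphic to $S^{n-1}$.
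\end{thm}

The restriction $n\geq4$ is necessary by \cite{Alm,Cal}. In the construction it provides room for the complex coordinate $\zeta$.

To state the result more precisely, let $G$ be the group of symmetries of (\ref{eq:alg}) generated by $O(n-4)$ acting on $w$ and by
\[ (z,\zeta)\mapsto(e^{i\theta}z,e^{im\theta}\zeta),\qquad (z,\zeta)\mapsto(\bar z,\bar\zeta),\qquad (\tau,\zeta)\mapsto(-\tau,-\zeta). \]

\begin{thm}\label{th:precise}
Let $n\geq4$. For every sufficiently large integer $m$ the unit sphere $S^n$ contains a closed embedded $G$-invariant minimal hypersurface $\Sigma_m$ such that:

(i) $\Sigma_m$ is smoothly isotopic to an equator;

(ii) as $m\to\infty$, $\Sigma_m$ converges to $E\cup N$ as a varifold, and smoothly with multiplicity one away from $E\cap N$;

(iii) its second fundamental form satisfies $m/C\leq\max|A|\leq Cm$, where $C=C(n)$.
\end{thm}

The scalar curvature of $\Sigma_m$ is $(n-1)(n-2)-|A|^2$, so Theorem~\ref{th:main} follows from (i) and (iii). The volumes of the $\Sigma_m$ are bounded. Hence the compactness theorem of Choi and Schoen \cite{CSc} fails in every higher dimension, even for unknotted hyperspheres of bounded volume. For even $m$ the group $G$ contains the antipodal map, and this gives a second application.

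\begin{thm}\label{th:rp}
For every $n\geq4$ the round $\bbR\bbP^n$ contains infinitely many pairwise non-isometric embedded minimal hypersurfaces diffeomorphic to $\bbR\bbP^{n-1}$.
\end{thm}

The first counterexamples to Chern's question are due to Hsiang \cite{Hs1,Hs2}, who found infinitely many for $n=4,5,6,7,8,10,12,14$. See also \cite{HSt}, and \cite{CSch,WWZ} for other constructions in low dimensions. Hsiang's geodesics oscillate around an unstable cone, and the oscillation is lost in high dimensions. For instance, when $p\geq4$ an $O(p)\times O(p)$-invariant minimal hypersphere in $S^{2p}$ is an equator \cite{Rig}. Tomter \cite{Tom} found a non-equatorial example in each even dimension, and Hsiang and Tomter \cite{HTo} found immersed examples in all dimensions $n\geq4$. The odd dimensions $n\geq9$ were settled recently by Qin, Wang and Zhou \cite{QWZ}, who give an example in each by a proof that uses interval arithmetic. Our proof is independent of these. It is the same in all dimensions and uses no computer.

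The idea of replacing an intersection by a Scherk surface is due to Traizet \cite{Tra} and Kapouleas \cite{Kap}. The use of reflections in a sphere goes back to Lawson \cite{Law}; see also \cite{CSo}. Twisted Scherk surfaces appear in \cite{Kar} and higher-dimensional ones in \cite{Pac}. What is particular to our construction is that the Scherk hypersurface follows a helicoid inside $E\cap N$, and this keeps the topology trivial.

Section~\ref{sec:coord} sets up coordinates. In Section~\ref{sec:scherk} we construct the Scherk hypersurface and find its Jacobi fields. In Section~\ref{sec:glue} we attach it to $E$ and $N$ and perturb the result to a minimal hypersurface. The topology is determined in Section~\ref{sec:top}.

\section{Two crossing geodesics.}\label{sec:coord}
From now on the sphere has radius $m\sqrt{n-1}$. The integer $m$ is large, and constants are independent of it. Put $r=m\sqrt{n-2}$, so that
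\[ N=\{|z|=m\}=S^1(m)\times S^{n-2}(r),\qquad K:=E\cap N=S^1(m)\times S^{n-3}(r). \]
The Jacobi operator of $N$ is $\Delta+2m^{-2}$. The eigenvalues of $-\Delta$ on $S^{n-2}(r)$ are $j(j+n-3)/r^2$, and $j(j+n-3)$ takes the values $0,n-2,2n-2,\ldots$, which miss $2(n-2)$. Thus
\begin{equation}\label{eq:nondeg}
\text{$N$ has no non-zero Jacobi field that is constant on the $S^1$ factor.}
\end{equation}

Write a point of $K$ as $k=(s,q)$, where $z=me^{is/m}$ and $q=(\zeta,w)\in S^{n-3}(r)$. Let $t$ be the signed distance from $K$ inside $N$, with the sign of $\tau$. Let $x$ be the signed distance from $N$, increasing with $|z|$. For a small fixed $c_0$, on $\{|x|\leq 3c_0m\}$ we have the nearest point projection $\Pi$ to $N$, and the metric is
\begin{equation}\label{eq:metric}
g=dx^2+\alpha(x/m)^2ds^2+\beta(x/m)^2\big(dt^2+\cos^2(t/r)\,dq^2\big).
\end{equation}
Here $\alpha$ and $\beta$ are smooth, independent of $m$, and equal to $1$ at $0$. In these coordinates $N=\{x=0\}$ and $E=\{t=0\}$. Near $K$ we compare $g$ with the product metric $g_0=dx^2+dt^2+ds^2+dq^2$ on $\bbR^2\times K$.

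On $K$ define
\[ \psi={\rm Re}(e^{-is}\zeta),\qquad P=\{\psi>0\},\qquad d={\rm dist}(\cdot,\partial P). \]
The group $G$ acts on $\bbR^2\times K$. Each element preserves $x$ and multiplies $t$ and $\psi$ by a common sign, which we call the {\em sign} of the element. A function is {\em odd} if every element of $G$ multiplies it by its sign. We also use
\[ \iota(x,t,s,q)=(x,-t,s+\pi,q),\qquad \sigma(x,t,s,q)=(-x,t,s+\pi,q). \]
The map $\iota$ belongs to $G$ and has sign $-1$. The map $\sigma$ is an isometry of $g_0$ but not of $g$.

\begin{lemma}\label{th:helicoid}
The boundary $\partial P$ is a smooth minimal hypersurface of $K$, with a collar of uniform width and uniform bounds on all derivatives. Each point with $t=\psi=0$ is fixed by an element of $G$ of sign $-1$. On $P$ we have $d<\pi/2$ and $\Delta d\leq0$ in the barrier sense, and $|\Delta d|\leq Cd$ on the collar.
\end{lemma}
\begin{proof}
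As $m\to\infty$, near points where $|\zeta|$ stays bounded, $\partial P$ converges smoothly to the product of a helicoid and a Euclidean space. Near points where $|\zeta|\to\infty$ it is given by $\cos(s-\arg\zeta)=0$ and converges to a family of parallel hyperplanes. This gives the uniform bounds.

The element
\[ (t,s,\zeta)\mapsto(-t,\,2s_0-s,\,-e^{2is_0}\bar\zeta) \]
of $G$ has sign $-1$ and fixes the points with $t=\psi=0$ and $s=s_0$. It reverses the normal of $\partial P$ there, so $\partial P$ is minimal. Since $K$ has non-negative Ricci curvature, the Laplacian comparison theorem gives $\Delta d\leq0$. On the collar $\Delta d$ is uniformly smooth and vanishes on $\partial P$.

Finally, from any point of $P$ one reaches $\partial P$ by changing $s$ by at most $\pi/2$. This path does not meet $\partial P$ orthogonally, because $\psi$ also varies with $\arg\zeta$. Hence $d<\pi/2$.
\end{proof}

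\section{Scherk hypersurfaces.}\label{sec:scherk}
In this section the metric is $g_0$.

\subsection{Construction}
We look for a minimal hypersurface asymptotic to $\{xt=0\}$ that passes through this set along $\partial P$. Put $\Gamma=\{x=t=\psi=0\}$.

\begin{prop}\label{th:model}
There is a properly embedded minimal hypersurface $S\subset\bbR^2\times K$, invariant under $G$, under $\sigma$ and under $x\leftrightarrow t$. It has a positive and a negative side, which are exchanged by $\sigma$ and by the elements of $G$ of sign $-1$. Let $\nu$ be the unit normal pointing to the positive side, and put $Z=\nu_x$ and $S^+=S\cap\{t>0\}$. Then:

(i) $S$ has a tubular neighbourhood of uniform width, and its curvature and all derivatives of its curvature are uniformly bounded;

(ii) for some $T$, the part $S\cap\{|t|\geq T\}$ is a graph $x=\phi(t,k)$, where $\phi$ and all its derivatives are $O(e^{-|t|})$, and $|Z|\geq1/2$ there;

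(iii) $\partial S^+=\{t=\psi=0\}$, and $tZ>0$ where $t\neq0$; on $\Gamma$ we have $\nu=-\nabla\psi/|\nabla\psi|$; a point $(0,0,k)$ with $\psi(k)\neq0$ lies on the side with the sign of $-\psi(k)$;

(iv) for each $T_1$, the function $Z$ is uniformly comparable to $\min\{1,{\rm dist}(\cdot,\partial S^+)\}$ on $S^+\cap\{|x|\leq T_1\}$. A point of this set at a definite distance from $\partial S^+$ can be joined to $\{t\geq T+1\}$ by a path in $S^+$ of bounded length that stays at a definite distance from $\partial S^+$.
\end{prop}
We call $S\cap\{|t|\geq T\}$ the {\em vertical wings} and $S\cap\{|x|\geq T\}$ the {\em horizontal wings}. By symmetry the latter are also exponentially decaying graphs.

\begin{proof}
{\em Existence.} Put $y=(x+t)/\sqrt2$ and $\xi=(x-t)/\sqrt2$. We solve the minimal surface equation for a graph $y=h(\xi,k)$ over $\bbR\times P$ with boundary values $|\xi|$. The function $|\xi|$ is a subsolution.

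Scherk's surface $\sinh x\sinh t=\sin d$ in $\bbR^3$ is, for $x,t\geq0$, the graph $y=\Psi(\xi,d)$, where
\[ \cosh\sqrt2\,\Psi=\cosh\sqrt2\,\xi+2\sin d. \]
Now let $d$ be the distance function on $P$. The minimal surface operator applied to $\Psi(\xi,d)$ equals $\Psi_d\,\Delta d/\sqrt{1+|\nabla\Psi|^2}$. By Lemma~\ref{th:helicoid} we have $\Psi_d>0$ and $\Delta d\leq0$, so $\Psi(\xi,d)$ is a supersolution in the barrier sense of \cite{Cal2}.

We use two standard facts about minimal graphs in a product \cite{Spr}. The Dirichlet problem is solvable on small balls. Also, if a solution has oscillation at most $\Lambda\rho$ on a ball of radius $\rho\leq1$, its gradient at the centre is bounded in terms of $\Lambda$ and the local geometry. So Perron's method applies, and the supremum $h$ of the subsolutions below $\Psi$ is a solution with
\[ |\xi|\leq h\leq\Psi. \]
It is even in $\xi$ and invariant under the elements of $G$ of sign $+1$. Since $|\Psi_\xi|\leq1$, the operation $h\mapsto h(\xi+c,\cdot)-|c|$ preserves the class of subsolutions below $\Psi$. Therefore $|h_\xi|\leq1$.

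Let $S_1$ be the graph of $h$, and let $S$ be the closure of $S_1\cup\iota S_1\cup\sigma S_1\cup\iota\sigma S_1$. Over $P$, the positive side consists of the region above $S_1$ and its image under $\iota\sigma$. Over $\{\psi<0\}$ the sides are determined by symmetry.

{\em Regularity away from $\Gamma$.} Fix a small $\delta>0$. On $\{d\geq\delta\}$ the interior gradient estimate applies. On $\{|\xi|\geq\delta\}$ we have
\[ 0\leq h-|\xi|\leq C_\delta\, e^{-\sqrt2|\xi|}\,d. \]
Here the same estimate, on balls of radius $d/2$, bounds the gradient up to the boundary. The boundary estimates of \cite[Chapters 6 and 13]{GTr} then bound all derivatives. Since $h-|\xi|$ solves a linear equation with zero boundary values, its derivatives are $O(e^{-\sqrt2|\xi|})$.

The function $h-\xi$ is non-negative, solves a linear equation, and is at least $2$ where $\xi=-1$. Harnack's inequality, Hopf's lemma and evenness in $\xi$ give
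\begin{equation}\label{eq:lower}
h-|\xi|\geq c_\delta\, d\qquad\text{where $|\xi|\leq2$ and $\max\{|\xi|,d\}\geq\delta$.}
\end{equation}

Consider a point of the edge $\{t=\psi=0,\ x>0\}$. The element of Lemma~\ref{th:helicoid} that fixes it takes $S_1$ to $\iota S_1$. It reverses $\nabla t$ and $\nabla\psi$, so it acts as $-1$ on the normal plane of the edge. The two pieces therefore have opposite conormals, and together they form a smooth minimal hypersurface. The other edges follow by symmetry.

{\em Regularity along $\Gamma$.} Let $F=xt-\epsilon d$. On $\{F=0\}$, in the collar,
\[ |\nabla F|^3\,{\rm div}\frac{\nabla F}{|\nabla F|}=-\epsilon\big((x^2+t^2+\epsilon^2)\Delta d+2d\big). \]
Since $|\Delta d|\leq Cd$, this is negative when $x,t,\epsilon$ are small and $d>0$. Thus $\sqrt{\xi^2+2\epsilon d}$ is a subsolution on $\{|\xi|\leq\delta,\ d\leq\delta\}$ for small $\delta$ and $\epsilon$. Fix $\delta$. By (\ref{eq:lower}) we can choose $\epsilon$, independent of $m$, so that this subsolution lies below $h$ on the boundary of its domain, and hence everywhere on it.

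Let $B_\rho$ be a small ball centred on $\Gamma$, and let $U$ be the part of $B_\rho$ over $P$ that lies above $S_1$. We have just shown that
\[ U\subset\{x>0,\ t>0,\ 0<\epsilon d\leq xt\}. \]
So $\partial U$ consists of $S_1\cap B_\rho$, part of $\{x>0,\ t>0,\ \psi=0\}\cap B_\rho$, and a part of $\partial B_\rho$ of area $O(\rho^n)$. The unit normal of $S_1$, extended independently of $y$, is divergence free. Apply the divergence theorem on $U$ and add the four pieces. With $\omega_{n-1}$ the volume of the unit ball,
\[ |S\cap B_\rho|\leq(1+C\rho)\,\omega_{n-1}\rho^{n-1}. \]
Since $\Gamma$ has codimension two in $S$, this bound allows us to cut off near $\Gamma$ in the first variation formula. Hence $S$ is a stationary integral varifold. Allard's theorem \cite{All} says that such a varifold is a smooth graph, with uniform estimates, near a point of its support at which a small ball has area ratio sufficiently close to one. So $S$ is uniformly smooth near $\Gamma$, and it is tangent to $\{\psi=0\}$ along $\Gamma$. Together with the previous step this proves (i) and (ii).

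{\em Positivity.} Since $|h_\xi|\leq1$, we have $Z\geq0$ on $S_1$. Also $Z\circ\sigma=Z$, so $Z\geq0$ on $S^+$. The function $Z$ is an odd Jacobi field and tends to $1$ as $t\to\infty$. The strong maximum principle now gives (iii). For the paths in (iv), move in $S_1$ or $\sigma S_1$ until $d$ has a definite size, and then decrease $\xi$. Harnack's inequality along these paths and Hopf's lemma give the estimate for $Z$.
\end{proof}

\subsection{Jacobi fields}
Let $m\to\infty$ and choose base points on $K$. A subsequence of the hypersurfaces $S$ converges smoothly to a minimal hypersurface in $\bbR^n$, which we call a {\em limit model}. It depends on how far the base points are from the axis $\zeta=0$, but we do not need to identify it. It is invariant under $\iota$ and inherits (i), (ii) and (iv). In this subsection $S$ is a limit model and $S^+$ is the limit of the upper halves.

If a smooth function $u$ vanishes on $\partial S^+$, then $\omega=u/Z$ is smooth up to $\partial S^+$. The Jacobi equation for $u$ becomes
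\begin{equation}\label{eq:div}
{\rm div}(Z^2\nabla\omega)=0.
\end{equation}
Test functions for (\ref{eq:div}) need not vanish on $\partial S^+$, since $Z$ does.

\begin{lemma}\label{th:coercive}
If $\omega$ is Lipschitz with compact support on $\overline{S^+}$ and vanishes for $t\geq T+1$, then
\[ \int_{S^+} Z^2\omega^2\leq C\int_{S^+} Z^2|\nabla\omega|^2. \]
\end{lemma}
\begin{proof}
Put $u=Z\omega$ and
\[ I=\int Z^2|\nabla\omega|^2=\int\big(|\nabla u|^2-|A|^2u^2\big). \]
We first show that $\int_{|x|\leq T_1}u^2\leq C(T_1)I$ for each $T_1$. Let $a$ be the distance from $\partial S^+$. Along a normal segment of fixed length $a_0$ we have
\[ a\,|\omega(a)-\omega(a_0)|\leq\int_a^{a_0}b\,|\omega'(b)|\,db. \]
By (iv), this reduces the claim to points at a definite distance from $\partial S^+$. There we apply the ordinary Poincar\'e inequality along chains of balls leading to $\{t\geq T+1\}$. On these balls $Z$ is bounded below, and the chains have bounded overlap.

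The horizontal wings of $S^+$ are graphs over domains that meet each $s$-line in intervals of length $\pi$, and $u$ vanishes at the ends of these intervals. So for all $T_1\geq T$,
\[ \int_{|x|\geq T_1}u^2\leq C_0\int|\nabla u|^2=C_0I+C_0\int|A|^2u^2. \]
Choose $T_1$ so that $C_0|A|^2\leq1/2$ on $\{|x|\geq T_1\}$. The lemma follows.
\end{proof}

The next proof is a compactness argument of the kind used in homogenisation \cite{ALi}. On a large scale, (\ref{eq:div}) is the Neumann problem on a half-space.

\begin{prop}\label{th:liouville}
Let $u$ be a Jacobi field on $S^+$ that vanishes on $\partial S^+$ and satisfies $|u(p)|\leq C(1+|p|)^{3/4}$. Then $u$ is a constant multiple of $Z$.
\end{prop}
\begin{proof}
Put $\omega=u/Z$, $e_R=e^{-|p|/R}$ and
\[ \cE(R)=\int_{S^+}Z^2|\nabla\omega|^2e_R^2. \]
Test (\ref{eq:div}) with $(\omega-c)e_R^2$, after cutting off at infinity. For every constant $c$ this gives
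\begin{equation}\label{eq:cacc}
\cE(R)\leq4R^{-2}\int_{S^+}Z^2(\omega-c)^2e_R^2.
\end{equation}
Hence $\cE(R)\leq CR^{n-3/2}$ for $R\geq1$. Suppose $\omega$ is not constant, and put $\kappa=n-5/4$. Then $R^{-\kappa}\cE(R)$ is positive and tends to $0$. Let $R_j$ maximise it on $[j,\infty)$, so that
\[ \cE(\rho R_j)\leq\rho^\kappa\cE(R_j)\qquad\text{for all }\rho\geq1. \]

Identify the wing $W=\{t\geq T\}$ with a half-space in $\bbR^{n-1}$ and shrink it by the factor $R_j$. Let $c_j$ be the mean of $\omega$ on the unit half-ball, and put
\[ \omega_j=\big(R_j^{3-n}\cE(R_j)\big)^{-1/2}(\omega-c_j). \]
The Dirichlet energy of $\omega_j$ on the half-ball of radius $\rho\geq1$ is at most $C\rho^\kappa$. A subsequence therefore converges to some $\omega_\infty$, weakly in $H^1$ and strongly in $L^2$ on each half-ball.

Test (\ref{eq:div}) with $\eta(p/R_j)$, where $\eta\in C_c^\infty(\bbR^n)$. Since $Z$ decays exponentially on the horizontal wings, its square has integral $O(R^{n-2})$ over $\{t\leq T\}\cap B_R$. By the Cauchy--Schwarz inequality, the contribution of $\{t\leq T\}$ to the normalised identity is $O(R_j^{-1/2})$. By (ii), the coefficients on $W$ converge boundedly to the Euclidean ones. So $\omega_\infty$ is harmonic on the half-space with Neumann boundary condition. Since $\kappa<n-1$, it is constant, and its mean is zero.

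By the Poincar\'e inequality, the $L^2$ norms of $\omega_j$ on large half-balls grow at most polynomially in the radius, uniformly in $j$. We conclude that
\begin{equation}\label{eq:wing}
\int_W(\omega-c_j)^2e_{R_j}^2=o\big(R_j^2\,\cE(R_j)\big).
\end{equation}

Now multiply $(\omega-c_j)e_{R_j}$ by a function of $t$ equal to $1$ for $t\leq T$ and to $0$ for $t\geq T+1$. Apply Lemma~\ref{th:coercive}, after cutting off at infinity. The term containing $\nabla e_{R_j}$ has a factor $R_j^{-2}$ and can be absorbed, leaving
\[ \int_{t\leq T}Z^2(\omega-c_j)^2e_{R_j}^2\leq C\cE(R_j)+C\int_W(\omega-c_j)^2e_{R_j}^2. \]
With (\ref{eq:cacc}) and (\ref{eq:wing}) this gives $\cE(R_j)=o(\cE(R_j))$, a contradiction.
\end{proof}

\section{Gluing.}\label{sec:glue}
\subsection{An approximate solution}
Fix a smooth function $\chi$ with values in $[0,1]$, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put $\ell=3\log m$, and call $\{|x|,|t|\leq\ell+1\}$ the {\em layer}. We regard it as a subset of the sphere.

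Multiply the graph function of the vertical wings of $S$ by $\chi(|t|-\ell)$, and that of the horizontal wings by $\chi(|x|-\ell)$. Outside the layer continue the hypersurface by $N\cup E$. The result is a closed embedded $G$-invariant hypersurface $\Sigma$ of the sphere, which satisfies (i) of Proposition~\ref{th:model}. Its part in the layer is $\sigma$-invariant.

From now on $\nu$, the mean curvature $H={\rm div}\,\nu$ and the Jacobi operator $L$ are those of $\Sigma$ in the metric $g$. Put $Z=\langle\partial_x,\nu\rangle$, extended by zero over the rest of $E$. Both $H$ and $Z$ are odd. Let $D$ be the distance from $K$.

Translation in $x$ is an isometry of $g_0$ but not of $g$. Its effect on the mean curvature is measured by
\[ \cV=LZ-\langle\partial_x,\nabla H\rangle=-\frac{d}{dc}\Big|_{c=0}H(\Sigma;g_c), \]
where $g_c$ is (\ref{eq:metric}) with $x$ replaced by $x+c$.

\begin{lemma}\label{th:error}
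Outside the layer $H=0$ and $\cV=2m^{-2}Z$. In the layer, with the same bounds for all derivatives,
\[ H=O(m^{-1}e^{-D/2}),\qquad \cV=m^{-1}\cV_1+O(m^{-2}\ell),\qquad \cV_1=O(e^{-D}), \]
where $\cV_1\circ\sigma=-\cV_1$.
\end{lemma}
\begin{proof}
The first statement holds because $N$ and $E$ are minimal. In the layer $g-g_0=O((1+D)/m)$. The hypersurfaces $\{x=0\}$ and $\{t=0\}$ are minimal for both metrics, and the wings are within $O(e^{-D})$ of them. So the change of metric alters $H$ by $O(m^{-1}(1+D)e^{-D})$. The cut-off contributes $O(e^{-\ell})=O(m^{-3})$. This proves the bound on $H$.

By (\ref{eq:metric}), the derivative of $g_c$ at $c=0$ is $m^{-1}\dot g+O(m^{-2}\ell)$, where
\[ \dot g=2\alpha'(0)\,ds^2+2\beta'(0)(dt^2+dq^2). \]
Let $-\cV_1$ be the derivative of $H(\Sigma;g_0+\epsilon\dot g)$ at $\epsilon=0$. This gives the expansion of $\cV$. The metrics $g_0+\epsilon\dot g$ are $\sigma$-invariant and $\sigma$ exchanges the sides of $\Sigma$, so $\cV_1\circ\sigma=-\cV_1$. Both $\{x=0\}$ and $\{t=0\}$ are minimal in these metrics, so $\cV_1=O(e^{-D})$.
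\end{proof}

\subsection{The linear problem}
The error $H$ will displace $\Sigma$ along $\partial_x$ by an amount of order one, which is the size of the Scherk hypersurface itself. We therefore split a normal variation into a slowly varying translation and a small remainder.

Let $u$ be an odd function on $\Sigma$. Using $\Pi$, regard $U=u/Z$ as a function on $N\cap\{|t|\geq T\}$. Put $\bar U(k)=\frac12\big(U(T+1,k)+U(-T-1,k)\big)$, and define a $G$-invariant function on $N$ by
\[ f=\chi(|t|-T-1)\,\bar U+\big(1-\chi(|t|-T-1)\big)\,U. \]
For a function $f$ on $N$ write $\tilde f=\chi(|x|/(c_0m)-1)\,f\circ\Pi$. Finally define $v$ by
\[ u=\tilde fZ+v. \]
Then $v$ is odd and vanishes for $|t|\geq T+2$. The pair $(f,v)$ depends linearly on $u$, and $u=Z$ gives $(f,v)=(1,0)$.

Let $F_u$ be the map that moves a point $p\in\Sigma$ a distance $v(p)$ along the normal geodesic, and then a distance $\tilde f(p)$ along the flow of $\partial_x$. It is $G$-equivariant, so its mean curvature $\cH(u)$ is odd. The derivative of $\cH$ at $0$ is $-\cL$, where
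\[ \cL u=Lu-\tilde f\,\langle\partial_x,\nabla H\rangle. \]
In particular $\cL Z=\cV$.

Put $\varrho=1+|t|$ on $N$ and on $\Sigma$, with $t=0$ on $E$. For a function or tensor, let $\|\cdot\|_{j,a}$ be the supremum over $p$ of $\varrho(p)^{-a}$ times its scale-invariant $C^{j,1/2}$ norm on the ball of radius $c\varrho(p)$ about $p$. Here $c$ is a small fixed constant. Define
\[ \|u\|_*=\sup|f|+m^{3/4}\big(\|\nabla f\|_{1,-1/4}+\|v\|_{2,0}\big),\qquad \|\varphi\|_{**}=m\|\varphi\|_{0,-5/4}. \]
Two points of $N$ can be joined by moving away from $K$, across, and back. Integrating $\nabla f$ along such a path gives
\begin{equation}\label{eq:holder}
|f(p)-f(p')|\leq C\big({\rm dist}(p,p')/m\big)^{3/4}\|u\|_*.
\end{equation}
Since $\varrho\leq Cm$, Lemma~\ref{th:error} gives
\begin{equation}\label{eq:HV}
\|H\|_{**}\leq C,\qquad \|\cV\|_{0,-5/4}\leq Cm^{-3/4}.
\end{equation}

The next lemma says that on large scales $f$ does not see the Scherk hypersurface. It nearly solves the Jacobi equation on all of $N$.

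\begin{lemma}\label{th:weak}
Let $1\leq R\leq Cm$. Suppose $\eta$ is supported in a ball of radius $R$ in $N$ and $|\eta|+R|\nabla\eta|\leq C$. Then
\[ \Big|\int_N\big(\langle\nabla\eta,\nabla f\rangle-2m^{-2}\eta f\big)\Big|\leq CR^{n-3}\Big(m^{-3/4}\|u\|_*+\frac Rm\|\cL u\|_{**}\Big). \]
\end{lemma}
\begin{proof}
Assume $\|u\|_*=1$. Green's formula on $\Sigma$ gives
\begin{equation}\label{eq:green}
\int\tilde\eta Z\,\cL u=-\int\big\langle\nabla\tilde\eta,\,Z^2\nabla\tilde f+Z\nabla v-v\nabla Z\big\rangle+\int\tilde\eta\,v\,LZ+\int\tilde\eta\tilde fZ\cV.
\end{equation}
The function $Z$ decays exponentially on the horizontal wings, and $(1+|t|)^{-5/4}$ is integrable. So the left side is $O(m^{-1}R^{n-2})\|\cL u\|_{**}$. We show that the right side equals
\[ -\int_N\big(\langle\nabla\eta,\nabla f\rangle-2m^{-2}\eta f\big)+O(m^{-3/4}R^{n-3}). \]

In the first integral, $\nabla f$, $v$ and $\nabla v$ are $O(m^{-3/4})$, and $\nabla\eta=O(1/R)$. By the exponential decay of the wings, this integral differs from $\int_N\langle\nabla\eta,\nabla f\rangle$ by $O(m^{-3/4}R^{-1}R^{n-2})$. By Lemma~\ref{th:error}, the second integral is $O(m^{-7/4}R^{n-2})$.

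Outside the layer the third integral agrees with $2m^{-2}\int_N\eta f$. Inside the layer, $2m^{-2}\int_N\eta f$ is $O(m^{-2}\ell R^{n-2})$. There the third integral is
\[ m^{-1}\int\tilde\eta\tilde f\,Z_0\cV_1\,d\mu_0+O(m^{-2}\ell^2R^{n-2}), \]
where $Z_0$ and $d\mu_0$ are computed with $g_0$. Now $\sigma$ preserves $Z_0$ and $d\mu_0$ and reverses the sign of $\cV_1$. So we may replace $\tilde\eta\tilde f$ by
\[ \tfrac12\big(\tilde\eta\tilde f-(\tilde\eta\tilde f)\circ\sigma\big)=O(R^{-1}+m^{-3/4}). \]
The displayed integral is therefore $O(m^{-1}R^{n-3}+m^{-7/4}R^{n-2})$. Since $R\leq Cm$, all these errors are $O(m^{-3/4}R^{n-3})$.
\end{proof}

\begin{prop}\label{th:linear}
For large $m$, the operator $\cL$ is an isomorphism from odd $C^{2,1/2}$ functions to odd $C^{0,1/2}$ functions, and $\|u\|_*\leq C\|\cL u\|_{**}$.
\end{prop}
\begin{proof}
The operator $\cL$ is a compact perturbation of $L$, so it is Fredholm of index zero. It is enough to prove the estimate. If it fails, there are $m\to\infty$ and functions $u=u_m$ with $\|u\|_*=1$ and $\|\cL u\|_{**}\to0$. We pass to subsequences freely.

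Shrink $N$ by the factor $m$. By (\ref{eq:holder}) the functions $f$ converge uniformly, and by Lemma~\ref{th:weak} with $R$ comparable to $m$ the limit is a Jacobi field. Each $f$ is invariant under $s\mapsto s+2\pi$, so the limit is constant on the $S^1$ factor. By (\ref{eq:nondeg}),
\begin{equation}\label{eq:sup}
\sup|f|\to0.
\end{equation}

Hence there are points $p=p_m$ at which the local norm in $m^{3/4}\|\nabla f\|_{1,-1/4}$ or in $m^{3/4}\|v\|_{2,0}$ is bounded away from zero. Let $k\in K$ be a nearest point to $p$, and put
\[ \hat u=m^{3/4}\big(u-f(k)Z\big). \]
This corresponds to the pair $m^{3/4}(f-f(k),v)$. By (\ref{eq:HV}) and (\ref{eq:sup}),
\begin{equation}\label{eq:rhs}
\|\cL\hat u\|_{0,-5/4}\to0.
\end{equation}
There are three cases.

(a) {\em $R=\varrho(p)$ tends to infinity.} Near $p$ we have $v=0$. Shrink $N$ by the factor $R$ about $k$, and consider $\hat f=(m/R)^{3/4}(f-f(k))$. If $R/m$ is bounded below, then $\hat f\to0$ uniformly by (\ref{eq:sup}).

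If $R/m\to0$, then by (\ref{eq:holder}) the functions $\hat f$ converge locally uniformly on $\bbR^{n-1}$. The limit vanishes at the origin and grows at most like the power $3/4$ of the distance. After this rescaling, the right side in Lemma~\ref{th:weak} is $O(R^{-3/4}+(R/m)^{1/4})$ and the term of order zero is $O((R/m)^{5/4})$. So the limit is harmonic, and hence zero.

In both situations, (\ref{eq:rhs}) and the Schauder estimates on a ball of radius $2cR$ show that the local norm at $p$ tends to zero.

(b) {\em The distance $D(p)$ is bounded.} Then $\Sigma$, based at $k$, converges to a limit model. By (\ref{eq:holder}) and (\ref{eq:rhs}), $\hat u$ converges locally to a Jacobi field that grows at most like the power $3/4$ of the distance. By Lemma~\ref{th:helicoid}, odd functions vanish on $\{t=\psi=0\}$, so the limit vanishes on $\partial S^+$. By Proposition~\ref{th:liouville} it equals $bZ$ on $S^+$ for some constant $b$, and by $\iota$ it equals $bZ$ everywhere.

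The associated pair is $(b,0)$, and its first entry vanishes at $k$. So $b=0$. The Schauder estimates give $\hat u\to0$ locally in $C^{2,1/2}$, so again the local norms at $p$ tend to zero.

(c) {\em $\varrho(p)$ is bounded and $D(p)\to\infty$.} Then $p$ lies far out on the sheet that follows $E$, and $\Sigma$, based at $p$, converges to $\bbR^{n-1}$. The function $Z$ tends to zero locally with all derivatives. So $\hat u-m^{3/4}v\to0$ locally in $C^{2,1/2}$, and $\hat u$ converges to a bounded harmonic function, which is constant. The map $\iota$ moves $p$ a bounded distance and reverses the sign of $\hat u$, so the constant is zero. By the Schauder estimates the local norm at $p$ tends to zero.

Each case contradicts the choice of $p$.
\end{proof}

\subsection{The nonlinear problem}
Write $\cH(u)=H-\cL u+Q(u)$.

\begin{lemma}\label{th:quad}
For each $\Lambda$, if $m$ is large and $\|u\|_*,\|u'\|_*\leq\Lambda$, then
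\[ \|Q(u)-Q(u')\|_{**}\leq C\Lambda m^{-1/2}\|u-u'\|_*. \]
\end{lemma}
\begin{proof}
Work on the ball of radius $c\varrho$ about $p$, where $\varrho=\varrho(p)$, and rescale it to unit size. Put $b=\tilde f(p)$. Translating by $b$ along $\partial_x$ only replaces $g$ by $g_b$, and by (\ref{eq:metric}) this metric depends smoothly on $b/m$. So $\varrho\,\cH(u)$ is a smooth function, with uniformly bounded derivatives, of the following quantities:
\begin{itemize}
\item the position in the rescaled ball;
\item the number $b/m$;
\item the rescaled two-jets of $(\tilde f-b)/\varrho$ and $v/\varrho$.
\end{itemize}
The last two items are linear in $u$, and they are $O(m^{-3/4}\varrho^{-1/4}\|u\|_*)$ in $C^{0,1/2}$. By Taylor's theorem, $Q(u)-Q(u')$ has local norm at most
\[ C\Lambda\, m^{-3/2}\varrho^{-3/2}\|u-u'\|_*. \]
Multiplying by $m\varrho^{5/4}$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:precise}, except (i)]
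By (\ref{eq:HV}), Proposition~\ref{th:linear} and Lemma~\ref{th:quad}, there is $\Lambda$ such that for large $m$ the map
\[ u\mapsto\cL^{-1}\big(H+Q(u)\big) \]
is a contraction of the ball $\|u\|_*\leq\Lambda$. Its fixed point satisfies $\cH(u)=0$.

The map that moves each point a distance $\tilde f$ along $\partial_x$ is a uniformly bi-Lipschitz diffeomorphism of the sphere. The map $F_u$ differs from its restriction to $\Sigma$ by $O(m^{-3/4})$ in $C^1$. Since $\Sigma$ has a tubular neighbourhood of uniform width, $F_u$ is an embedding. The same applies to $F_{\lambda u}$ for $0\leq\lambda\leq1$. Thus $\Sigma_m=F_u(\Sigma)$ is an embedded minimal hypersurface, equivariantly isotopic to $\Sigma$. It is smooth by elliptic regularity.

On each unit ball, $\Sigma_m$ is $C^2$-close to a translate of $\Sigma$. The curvature of $\Sigma$ is bounded. Its maximum is also bounded below, since a limit model is not a hyperplane. Rescaling to the unit sphere gives (iii).

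In the unit sphere, the part of $\Sigma_m$ coming from the layer has volume $O(\ell/m)$. The rest converges in $C^1$, with multiplicity one, to $E\cup N$. With elliptic regularity this gives (ii).
\end{proof}

\section{Change of topology.}\label{sec:top}
It remains to show that the singular limit $E\cup N$ has been replaced by a sphere. Fix a large $m$ and put
\[ \Phi_\epsilon=(|z|^2-m^2)\,\tau-\epsilon\,{\rm Re}(\bar z^m\zeta), \]
where $z,\tau,\zeta$ are now the coordinates of $\bbR^{n+1}$.

\begin{prop}\label{th:isotopy}
For small $\epsilon>0$, the set $\{\Phi_\epsilon=0\}$ is a smooth hypersurface of the sphere that is equivariantly isotopic to $\Sigma$.
\end{prop}
\begin{proof}
Take gradients and normals with respect to a $G$-invariant metric that equals $g_0$ on the layer. There
\[ \Phi_\epsilon=a(x)b(t)-\epsilon\,c(x,t)\,\psi, \]
where $a(0)=b(0)=0$ and $a'$, $b'$ and $c$ are positive. So
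\[ \langle\nabla\Phi_0,\nu\rangle=a'b\,\nu_x+ab'\,\nu_t. \]
Where $\Sigma=S$, this is positive off $\Gamma$, by Proposition~\ref{th:model}(iii) and the symmetry $x\leftrightarrow t$. Where the wings were cut off, one term is positive and dominates the other. Outside the layer, $\Sigma$ is a regular part of $\{\Phi_0=0\}$. On $\Gamma$ the expression vanishes, but there $-\langle\nabla(c\psi),\nu\rangle>0$. By compactness, for small $\epsilon$ the field $\nabla\Phi_\epsilon$ is transverse to $\Sigma$ and points to its positive side.

We claim that for small $\epsilon$, at each critical point of $\Phi_\epsilon$, the value of $\Phi_\epsilon$ is non-zero and has the sign of the side of $\Sigma$ on which the point lies. As $\epsilon\to0$, the critical points accumulate only at critical points of $\Phi_0$.

A critical point of $\Phi_0$ that is not in $K$ lies outside the layer and has $\Phi_0\neq0$. Outside the layer the two sides of $\Sigma$ are given by the sign of $\Phi_0$, so the claim holds near such points.

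At a critical point of $\Phi_\epsilon$ near $K$ we have $\nabla\psi=0$ and $x,t=O(\epsilon)$. So $\psi$ is bounded away from zero, and $\Phi_\epsilon=-\epsilon c\psi+O(\epsilon^2)$ has the sign of $-\psi$. The claim now follows from Proposition~\ref{th:model}(iii).

A gradient line of $\Phi_\epsilon$ crosses each of $\Sigma$ and $\{\Phi_\epsilon=0\}$ at most once, and does so transversally. By the claim, it crosses either of them exactly when it runs from negative critical values to positive ones. Sliding along the gradient lines gives the isotopy.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:precise}(i) and Theorem~\ref{th:rp}]
Put $X=(\tau,\zeta,w)\in\bbR^{n-1}$. Then $\Phi_\epsilon=\langle X,V(z)\rangle$, where
\[ V(z)=\big(|z|^2-m^2,\,-\epsilon z^m,\,0\big). \]
This vector never vanishes. Let $e(z)=V(z)/|V(z)|$. For each $z$, parallel transport along the curve $\lambda\mapsto e(\lambda z)$ in $S^{n-2}$ gives rotations $R_\lambda(z)\in SO(n-1)$ with $R_0(z)=I$ and $R_\lambda(z)e(0)=e(\lambda z)$. They depend smoothly on $\lambda$ and $z$. The diffeomorphisms
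\[ (z,X)\mapsto\big(z,R_\lambda(z)X\big),\qquad0\leq\lambda\leq1, \]
of the sphere carry the equator $E=\{\langle X,e(0)\rangle=0\}$ to $\{\Phi_\epsilon=0\}$. With Proposition~\ref{th:isotopy}, this shows that $\Sigma_m$ is isotopic to $E$. This completes the proofs of Theorems~\ref{th:main} and~\ref{th:precise}.

If $m$ is even, then $G$ contains the antipodal map. Also $V(-z)=V(z)$, so the diffeomorphisms above commute with the antipodal map. All the isotopies therefore descend to $\bbR\bbP^n$, and $\Sigma_m/\{\pm1\}$ is an embedded minimal hypersurface isotopic to a projective hyperplane. By Theorem~\ref{th:precise}(iii), infinitely many of these are pairwise non-isometric.
\end{proof}

\begin{thebibliography}{99}
\bibitem{All} W. K. Allard, {\em On the first variation of a varifold}, Ann. of Math. {\bf 95} (1972), 417--491.
\bibitem{Alm} F. J. Almgren, {\em Some interior regularity theorems for minimal surfaces and an extension of Bernstein's theorem}, Ann. of Math. {\bf 84} (1966), 277--292.
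\bibitem{ALi} M. Avellaneda and F.-H. Lin, {\em Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. {\bf 40} (1987), 803--847.
\bibitem{Cal2} E. Calabi, {\em An extension of E. Hopf's maximum principle with an application to Riemannian geometry}, Duke Math. J. {\bf 25} (1958), 45--56.
\bibitem{Cal} E. Calabi, {\em Minimal immersions of surfaces in Euclidean spheres}, J. Differential Geom. {\bf 1} (1967), 111--125.
\bibitem{CSch} A. Carlotto and M. B. Schulz, {\em Minimal hypertori in the four-dimensional sphere}, Ars Inven. Anal. (2023), Paper No. 8.
\bibitem{Che} S. S. Chern, {\em Differential geometry: its past and its future}, Actes du Congr\`es International des Math\'ematiciens (Nice, 1970), Gauthier-Villars, 1971, 41--53.
\bibitem{CSo} J. Choe and M. Soret, {\em New minimal surfaces in $S^3$ desingularizing the Clifford tori}, Math. Ann. {\bf 364} (2016), 763--776.
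\bibitem{CSc} H. I. Choi and R. Schoen, {\em The space of minimal embeddings of a surface into a three-dimensional manifold of positive Ricci curvature}, Invent. Math. {\bf 81} (1985), 387--394.
\bibitem{GTr} D. Gilbarg and N. S. Trudinger, {\em Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.
\bibitem{Hs1} W.-Y. Hsiang, {\em Minimal cones and the spherical Bernstein problem, I}, Ann. of Math. {\bf 118} (1983), 61--73.
\bibitem{Hs2} W.-Y. Hsiang, {\em Minimal cones and the spherical Bernstein problem, II}, Invent. Math. {\bf 74} (1983), 351--369.
\bibitem{HLa} W.-Y. Hsiang and H. B. Lawson, {\em Minimal submanifolds of low cohomogeneity}, J. Differential Geom. {\bf 5} (1971), 1--38.
\bibitem{HSt} W.-Y. Hsiang and I. Sterling, {\em Minimal cones and the spherical Bernstein problem, III}, Invent. Math. {\bf 85} (1986), 223--247.
\bibitem{HTo} W.-Y. Hsiang and P. Tomter, {\em On minimal immersions of $S^{n-1}$ into $S^n(1)$, $n\geq4$}, Ann. Sci. \'Ecole Norm. Sup. {\bf 20} (1987), 201--214.
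\bibitem{Kap} N. Kapouleas, {\em Complete embedded minimal surfaces of finite total curvature}, J. Differential Geom. {\bf 47} (1997), 95--169.
\bibitem{Kar} H. Karcher, {\em Embedded minimal surfaces derived from Scherk's examples}, Manuscripta Math. {\bf 62} (1988), 83--114.
\bibitem{Law} H. B. Lawson, {\em Complete minimal surfaces in $S^3$}, Ann. of Math. {\bf 92} (1970), 335--374.
\bibitem{Rig} {\em Minimal embedded hyperspheres with $O(p)\times O(q)$ symmetry}, preprint, arXiv:2612.13567.
\bibitem{NRu} P. Norbury and J. H. Rubinstein, {\em Closed geodesics on incomplete surfaces}, arXiv:math/0309159.
\bibitem{Pac} F. Pacard, {\em Higher dimensional Scherk's hypersurfaces}, J. Math. Pures Appl. {\bf 81} (2002), 241--258.
\bibitem{QWZ} Z. Qin, T. Wang and X. Zhou, {\em Chern's spherical Bernstein problem in odd dimensions}, arXiv:2612.11652.
\bibitem{Spr} J. Spruck, {\em Interior gradient estimates and existence theorems for constant mean curvature graphs in $M^n\times\bbR$}, Pure Appl. Math. Q. {\bf 3} (2007), 785--800.
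\bibitem{Tom} P. Tomter, {\em The spherical Bernstein problem in even dimensions and related problems}, Acta Math. {\bf 158} (1987), 189--212.
\bibitem{Tra} M. Traizet, {\em Construction de surfaces minimales en recollant des surfaces de Scherk}, Ann. Inst. Fourier {\bf 46} (1996), 1385--1442.
\bibitem{WWZ} T. Wang, Z. Wang and X. Zhou, {\em Equivariant min-max theory and the spherical Bernstein problem in $S^4$}, arXiv:2602.03984.
\end{thebibliography}

\end{document}
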